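\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mC}{\mathbb{C}}
\newcommand{\mK}{\mathbb{K}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\up}{{\uparrow}}
\newcommand{\down}{{\downarrow}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\gdim}{\operatorname{gdim}}
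\newcommand{\KR}{\operatorname{KR}}

\begin{document}

\title[A uniqueness theorem]{A uniqueness theorem for functorial quantum $\mathfrak{sl}_k$ knot invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the link homologies which categorify the HOMFLYPT skein relation and are local, meaning that they extend to oriented tangles compatibly with stacking, juxtaposition and duality. Under a finiteness and a positivity condition on the unknot, every such homology over $\mC$ is the $\mathfrak{sl}(k)$-homology of Khovanov and Rozansky for some $k$. Nothing is assumed about webs, foams or cobordism maps, and the Reidemeister moves need only hold up to unspecified isomorphisms. For theories with a single grading, the same axioms produce a spectral sequence starting from $\mathfrak{sl}(k)$-homology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

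For $k\geq 2$, two conditions single out the $\mathfrak{sl}(k)$ polynomial $\mathbf{P}_k$ among all link invariants: its value on the unknot is $[k]$, and it satisfies the skein relation
\[
q^k\,\mathbf{P}_k(L_+)-q^{-k}\,\mathbf{P}_k(L_-)=(q-q^{-1})\,\mathbf{P}_k(L_0).
\]
Kazhdan and Wenzl \cite{KW} showed that the tensor category behind $\mathbf{P}_k$ is similarly rigid. The purpose of this paper is to prove a theorem of this kind for the categorification $\KR_k$ of $\mathbf{P}_k$ due to Khovanov and Rozansky \cite{KR}.

The polynomial $\mathbf{P}_k$ has been categorified with matrix factorisations \cite{KR}, foams \cite{MSV,QR1}, category $\mathcal{O}$ \cite{Sussan,MS}, coherent sheaves \cite{CK} and diagram algebras \cite{We}. The construction of Mazorchuk and Stroppel \cite{MS} illustrates why these are hard to compare. Their functors satisfy the relations of \cite{MOY} and the Reidemeister moves, but only up to isomorphism, whereas link homology depends on the natural transformations. Agreement with $\KR_k$ was therefore left as a conjecture. Mackaay and Webster \cite{MW} later identified all these theories by categorical skew Howe duality, see also \cite{Ca1,QR1}. That method needs functors for all exterior powers and an action of a categorified quantum group on them. Cautis \cite{Ca2} reduced the data needed for such an action, and these results are the closest predecessors of ours. For $k=2$ there are also universality theorems for theories built from the cube of resolutions \cite{BN,Kh}, and axioms for Floer theories which come with such a cube \cite{BHL,Saltz}.

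None of these results says whether there could be other categorifications. We show that, among local ones, there are none. Three features of the statement should be noted.
\begin{itemize}
\item The grading on the homology of the unknot, its ring structure, and the shift categorifying $q^k$ are not prescribed. They are forced.
\item Only tangles appear in the hypotheses. The wide edge and its relations are constructed.
\item Invariance is assumed only in the weak sense of \cite{MS}. No relation between the Reidemeister isomorphisms is required.
\end{itemize}

\subsubsection*{Main results and plan of the paper}
A \emph{local skein invariant} (Definition~\ref{axioms}) assigns to each oriented tangle diagram $T$ a $1$-morphism $F(T)$ in a monoidal dg $2$-category with an additional grading. Isotopic diagrams have isomorphic images, and caps are adjoint to cups up to shift. The circle is a sum of $k$ shifted copies of the empty diagram, where $2\le k<\infty$, and the endomorphism ring of a strand is positively graded. Finally there is an exact triangle which lifts the skein relation. The homology of a link $L$ is $H(L)=\Hom(F(\emptyset),F(L))$.

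Let $\cS_n$ be the diagrammatic category of Soergel bimodules for the symmetric group $S_n$ acting on $\mC[x_1,\dots,x_n]$, and let $I_k$ be its monoidal ideal generated by $x_1^k,\dots,x_n^k$.

\begin{theorem}\label{main1}
Let $F$ be a bigraded local skein invariant over $\mC$, and let $k$ be the dimension of the homology of the unknot.
\begin{enumerate}
\item For every oriented link $L$ there is an isomorphism of bigraded vector spaces $H(L)\cong\KR_k(L)$.
\item Consider the tangles $T$ with $n$ upward endpoints at the bottom and at the top. The thick subcategory generated by the shifts of the $F(T)$ is equivalent to the bounded homotopy category of the Karoubi envelope of $\cS_n/I_k$. Braids correspond to shifted Rouquier complexes.
\end{enumerate}
\end{theorem}

In particular, the Alexander polynomial has no categorification of this kind. Floer-type constructions usually carry only one grading, and our proof treats that case at the same time.

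\begin{theorem}\label{main2}
Let $F$ be a singly graded local skein invariant over $\mC$, with $k$ as above. For every oriented link $L$ there is a spectral sequence converging to $H(L)$ whose second page is $\KR_k(L)$ with its total grading.
\end{theorem}

Section~\ref{S2} contains the axioms. In Section~\ref{S3} we close up one strand in the skein triangle, which determines the homology of the unknot and produces a wide edge. Section~\ref{S4} establishes the MOY relations. From then on the dimensions of all relevant morphism spaces can be calculated in the Hecke algebra, and in Section~\ref{S5} these dimensions force the defining relations of $\cS_n$. The theorems are proved in Section~\ref{S6}. We use three known results on $\cS_n$, stated as \textbf{Fact 1} to \textbf{Fact 3}. The last section discusses what the hypotheses exclude.

\subsubsection*{Notation:}
We write $[m]$ for the quantum integer and
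\[
\{m\}=q^{m-1}[m]=1+q^2+\dots+q^{2m-2}.
\]
Juxtaposition denotes composition of $1$-morphisms and horizontal composition of $2$-morphisms. Vertical composition is denoted by $\circ$.

\section{Local invariants of oriented tangles}\label{S2}

\subsection{Gradings}
Let $\mK$ be either $\mC$ or $\mC[\tau,\tau^{-1}]$, where $\tau$ has bidegree $(2,-2)$. We work with bigraded $\mK$-modules; all of them are free. The first degree is cohomological and is the only one which produces signs. The \emph{total degree} of $(i,j)$ is $i+j$, and \emph{degree $j$} means bidegree $(0,j)$.

The graded dimension $\gdim$ over $\mK$ counts a basis vector of bidegree $(i,j)$ as $t^iq^j$. If $\mK\neq\mC$ we impose $t^2=q^2$. A module is \emph{pure} if it has a basis in bidegrees of the form $(0,j)$. A pure module vanishes in odd cohomological degrees, and the coefficient of $q^j$ in its graded dimension is the complex dimension of its part of degree $j$.

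Our dg categories are $\mK$-linear and pretriangulated, with cohomological shift $[1]$ and internal shift $(1)$. We write $\Hom(X,Y)$ for the whole cohomology of the morphism complex. Its elements of bidegree $(i,j)$ are the morphisms $X\to Y[i](j)$ in the homotopy category. A \emph{shift} of $Y$ is any $Y[i](j)$.

\subsection{The axioms}
Consider a semistrict monoidal $2$-category (a Gray monoid), enriched in such dg categories, whose objects are the words in $\up$ and $\down$. Thus composition of $1$-morphisms is a dg bifunctor, and adding a strand on either side, as in $X\mapsto X\otimes\up$, is a dg functor compatible with composition. Moreover $1$-morphisms on disjoint intervals of strands commute, through \emph{interchange isomorphisms} which are natural and compatible with composition.

Isomorphisms and adjunctions are understood in the homotopy categories. We assume that idempotents split there, which can always be arranged. Let $\cC_n$ be the homotopy category of $1$-endomorphisms of $\up^n$, and let $\one_n$, or just $\one$, be its unit object.

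Choose $1$-morphisms for the two upward crossings $X_\pm$ and for the oriented cups and caps. Composing them assigns a $1$-morphism $F(T)$ to each tangle diagram $T$ in Morse position with upward crossings.

\begin{definition}\label{axioms}
We call $F$ a \emph{local skein invariant} if the following hold.
\begin{enumerate}[({A}1)]
\item If $T$ and $T'$ represent isotopic tangles, then $F(T)\cong F(T')$.
\item Each of the two cups has a right adjoint, which is a shift of the reflected cap. We have $\End(\one_0)=\mK$, and the circle is a direct sum of $k$ shifts of $\one_0$, for some $2\leq k<\infty$.
\item The algebra $A=\End(\one_1)$ equals $\mK\oplus A_+$, where $A_+$ lies in positive total degrees.
\item For some shift $\sigma$ of $F(X_-)$ and some $c\in\End(\one_2)$ of degree $2$, there is an exact triangle
\begin{equation}\label{skein}
\sigma\longrightarrow\sigma^{-1}\longrightarrow
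\Cone\bigl(c\colon\one(-1)\to\one(1)\bigr)\longrightarrow\sigma[1].
\end{equation}
\end{enumerate}
The \emph{homology} of a link $L$ is $H(L)=\Hom(\one_0,F(L))$.
\end{definition}

Here $\sigma^{-1}$ is the opposite shift of $F(X_+)$. It is inverse to $\sigma$ by (A1). The axioms are modelled on complexes of foams, see \cite{QR1,ETW,MWW}.

\emph{Bigraded} invariants are those with $\mK=\mC$. \emph{Singly graded} invariants are defined by the same axioms for ordinary $\mC$-linear dg categories, with $(1)$ read as $[1]$. They can be regarded as invariants over $\mC[\tau^{\pm1}]$. To do so, place the morphisms of degree $i+j$ in bidegree $(i,j)$ for all even $j$, adjoin the shift $(1)$ formally, and replace $\sigma$ by $\sigma[-1](1)$. Setting $\tau=1$ recovers the original homology.

From now on $F$ is a fixed local skein invariant over $\mK$.

\subsection{Closing a strand}
The next lemma is the analogue of the partial trace adjunction for Soergel bimodules in \cite{Ho}.

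\begin{lemma}\label{trace}
There is a fixed shift such that closing the last strand and applying this shift defines exact functors $\Tr\colon\cC_n\to\cC_{n-1}$ with the following properties.
\begin{enumerate}
\item $\Hom(X\otimes\up,Y)\cong\Hom(X,\Tr Y)$, naturally in $X$ and $Y$.
\item $\Tr\bigl((X\otimes\up)Y(X'\otimes\up)\bigr)\cong X\Tr(Y)X'$, and $\Tr(\up\otimes Y)=\up\otimes\Tr Y$.
\item $\End(\one_n)=A^{\otimes n}$ and $\Tr\one_n\cong\one_{n-1}\otimes_\mK A$. An element of $A$ on the last strand acts by multiplication on the second factor.
\end{enumerate}
The analogous statements hold for closing the first strand.
\end{lemma}

\begin{proof}
Bending the last lower endpoint upwards is the functor
\[
Y\longmapsto(Y\otimes\down)(\one_{n-1}\otimes\mathrm{cup}).
\]
It is an equivalence, since the interchange and zigzag isomorphisms show that bending back is a quasi-inverse. It sends $X\otimes\up$ to $(\one_{n-1}\otimes\mathrm{cup})X$. The adjunction in (A2) now gives (1), and the interchange isomorphisms give (2).

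By (1) we have $\Hom(\one_0,\Tr\one_1)\cong A$ as $A$-modules. Together with (A2) this proves (3) for $n=1$. Adding strands on the left and applying (1) again proves it for all $n$.
\end{proof}

Thus $A$ has dimension $k$. It is graded commutative, being the endomorphism algebra of a unit object. By the first Reidemeister move, $\Tr\sigma^{\pm1}$ is a shift of $\one_1$. Hence $\Hom(\one_2,\sigma^{\pm1})$ is free of rank one over the copy of $A$ on the first strand.

\begin{lemma}\label{generation}
Every $F(T)\in\cC_n$ lies in the triangulated subcategory generated by the shifts of braids. All morphism spaces in this subcategory are finite dimensional over $\mK$.
\end{lemma}

\begin{proof}
The triangle \eqref{skein} allows us to change a crossing, modulo diagrams with fewer crossings. Crossing changes turn $T$ into a split union of a braid and circles, and (A2) removes the circles. This proves the first claim. Its case $n=0$ shows that every $H(L)$ is finite dimensional. For braids $\beta,\beta'$, Lemma~\ref{trace} identifies $\Hom(F(\beta),F(\beta'))$ with a shift of the homology of the closure of $\beta^{-1}\beta'$.
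\end{proof}

\section{The unknot and the wide edge}\label{S3}

\begin{prop}[The unknot]\label{unknot}
We have $A=\mK[x]/(x^k)$ with $x$ of degree $2$, and $c=\lambda x\otimes1-1\otimes x$ for some $\lambda\in\mC^\times$.
\end{prop}

\begin{proof}
Give $A$ the structure of a strictly unital minimal $A_\infty$-model of the dg endomorphism algebra of $\one_1$. The operation $m_r$ has total degree $2-r$, so by (A3) it maps $A_+^{\otimes r}$ into $A_+$. Hence $A\to\mK$ is an augmentation. Apply the derived tensor product with $\mK$ to the morphism complex from $\one_1$ to an object, and take cohomology. This defines a homological functor $\Theta$ on $\cC_1$ such that $\Theta(\one_1)=\mK$ and $\Theta(a)=0$ for $a\in A_+$.

Let $-x$ be the image of $c$ in $(A/A_+)\otimes A=A$. By Lemma~\ref{trace}, $\Theta\Tr(c)$ is multiplication by $-x$ on $A$. Therefore $\Theta\Tr\Cone(c)$ has dimension $2\dim A/(x)$. On the other hand $\Theta\Tr\sigma^{\pm1}$ has dimension one, so \eqref{skein} gives
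\[
2\dim A/(x)\leq2.
\]
It follows that $A_+=(x)$, and hence $A=\mK[x]/(x^k)$.

For degree reasons $c=\lambda x\otimes1-1\otimes x$ with $\lambda\in\mC$. The same argument, closing the first strand, shows that $\lambda x$ generates $A_+$. As $k\ge2$, we get $\lambda\neq0$.
\end{proof}

Let $x_i\in\End(\one_n)$ be $\lambda^{-i}$ times the element $x$ on the $i$-th strand, and put $\alpha_i=x_i-x_{i+1}$. The copy of $c$ on the strands $i,i+1$ is then a non-zero multiple of $\alpha_i$. On two strands we write $R=\mK[x_1,x_2]/(x_1^k,x_2^k)$, and we rescale $c$ so that $c=\alpha_1$.

Let $u\colon\one(1)\to\sigma[1]$ and $u'\colon\sigma^{-1}\to\one(-1)[1]$ be the composites through $\Cone(c)$ obtained from \eqref{skein}. Define the \emph{wide edge} $B\in\cC_2$ as the fibre of $u'$. The octahedral axiom provides exact triangles
\begin{equation}\label{triangles}
\sigma\xrightarrow{\ \iota\ }B\xrightarrow{\ \pi\ }\one(1)\xrightarrow{\ u\ }\sigma[1],
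\qquad
\one(-1)\xrightarrow{\ \chi\ }B\longrightarrow\sigma^{-1}\xrightarrow{\ u'\ }\one(-1)[1],
\end{equation}
in which, after adjusting signs, $\pi\circ\chi=c$.

\begin{prop}[The wide edge]\label{wide}
\begin{enumerate}
\item The morphism $u$ generates $\Hom(\one,\sigma)$ as an $A$-module, and
\[
\Tr\sigma\cong\one[-1](1),\qquad\Tr\sigma^{-1}\cong\one[1](1-2k).
\]
\item $\Tr B\cong\bigoplus_{i=1}^{k-1}\one(1-2i)$. In particular $\Hom(\one,B)$ is pure, of graded dimension $q\{k\}\{k-1\}$. Its part of degree one is spanned by $\chi$, and $\chi\circ c\neq0$.
\item $\sigma B\cong B(-1)\cong B\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
The annihilator of $c$ in $R$ is generated by $\sum_ix_1^ix_2^{k-1-i}$. Both it and $R/(c)$ are free $A$-modules of rank one. Hence $N=\Hom(\one,\Cone(c))$ is free of rank two, with generators in bidegrees $(0,-1)$ and $(-1,2k-1)$. The first generator is the canonical map $\one(1)\to\Cone(c)$. By counting dimensions, the exact sequence
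\[
\Hom(\one,\sigma^{-1})\longrightarrow N\longrightarrow\Hom(\one,\sigma[1])
\]
is short exact.

Suppose that $u=0$. Then $\Hom(\one,\sigma[1])$ is generated by the image of the second generator, of total degree $2k-2$. The element $u'$ of $\Hom(\sigma^{-1},\one[1])\cong\Hom(\one,\sigma[1])$ has total degree $-1$, so it vanishes too. Both triangles \eqref{triangles} then split, and
\[
\sigma\oplus\one(1)\cong B\cong\one(-1)\oplus\sigma^{-1}.
\]
Each of the four summands has only scalar endomorphisms of bidegree $(0,0)$. By the Krull--Schmidt theorem, $\one(-1)$ is isomorphic to $\one(1)$ or to $\sigma$. The first contradicts (A3). The second is impossible because $\dim\End(\one_2)=k^2$, while $\dim\Hom(\one,\sigma)=k$.

So $u\neq0$. It has the lowest total degree occurring in $N$, and is therefore a generator. Consequently $\Hom(\one,\sigma^{-1})$ maps isomorphically onto the quotient of $N$ by the first generator. This proves (1), and also shows $u'\neq0$.

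By (1), the restriction of $\Tr u\colon\one(1)\otimes A\to\Tr\sigma[1]$ to the summand $\one(1)\otimes1$ is an isomorphism. The fibre $\Tr B$ is thus the sum of the remaining summands. Moreover $\pi\circ\chi\circ c=(x_1-x_2)^2\neq0$. This proves (2).

Finally, $u'\sigma$ and $\sigma u'$ are non-zero morphisms $\one\to\sigma[1](-1)$. By (1) they are scalar multiples of $u(-1)$. Taking fibres gives (3).
\end{proof}

\section{The MOY relations}\label{S4}

\subsection{Two strands}
For a polynomial $r$ in $x_1,x_2$, let $s(r)$ be obtained by exchanging the variables, and let $\partial(r)=(r-s(r))/(x_1-x_2)$.

\begin{prop}[The digon relation]\label{digon}
We have $BB\cong B(1)\oplus B(-1)$. There are morphisms $\mu\colon BB\to B$ and $\delta\colon B\to BB$ of degree $-1$ which make $B$ a Frobenius object with unit $\chi$ and counit $\pi$. They satisfy $\mu\circ\delta=0$. Furthermore
\begin{equation}\label{forcing}
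rB=Bs(r)+\chi\circ\partial(r)\circ\pi
\qquad\text{for every polynomial }r.
\end{equation}
\end{prop}

\begin{proof}
By Proposition~\ref{wide}, the spaces $\Hom(\one(1),B)$ and $\Hom(\sigma,B)\cong\Hom(\one,B(1))$ are pure. The first triangle in \eqref{triangles} therefore gives a short exact sequence
\begin{equation}\label{endB}
0\to\Hom(\one(1),B)\to\End(B)\to\Hom(\sigma,B)\to0.
\end{equation}
So $\End(B)$ is pure, of graded dimension $(1+q^2)\{k\}\{k-1\}$.

Compose both triangles \eqref{triangles} with $B$. The connecting maps become endomorphisms of $B$ of cohomological degree one, so they vanish. This gives the decomposition of $BB$, a section $\delta$ of $\pi B$, and a retraction $\mu$ of $\chi B$. The composite $\mu\circ\delta$ has degree $-2$ and is zero.

The endomorphism $B\pi\circ\delta$ is a scalar. Since $\pi\circ B\pi=\pi\circ\pi B$, composing with $\pi$ shows that this scalar is $1$. Likewise $\mu\circ B\chi=\id$. The parts of degree $-2$ of $\Hom(BBB,B)$, $\Hom(B,BBB)$ and $\End(BB)$ are one-dimensional. The two sides of the associativity relation both give $\id_B$ when composed with $\chi\chi B$, so they agree. Coassociativity is dual. The three morphisms
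\[
\delta\circ\mu,\qquad B\mu\circ\delta B,\qquad\mu B\circ B\delta
\]
agree for the same reason. The first two give $\id_B$ when placed between $\pi B$ and $\chi B$, and the first and third do so when placed between $B\pi$ and $B\chi$. Thus $B$ is a Frobenius object.

Next, $(\delta,\chi B)\colon B(1)\oplus B(-1)\to BB$ is an isomorphism, because its composite with $(\pi B,\mu)$ is unitriangular. The morphism $B\chi-\chi B$ is killed by $\mu$, so it has the form $\delta\circ w$. Applying $\pi B$ gives $w=\chi\circ\pi-cB$, and applying $B\pi$ gives $w=Bc-\chi\circ\pi$. Hence
\begin{equation}\label{twice}
cB+Bc=2\,\chi\circ\pi.
\end{equation}

It remains to prove \eqref{forcing}. As $\sigma$ is invertible, there is a graded automorphism $s'$ of $R$ with $r\sigma=\sigma s'(r)$. Composing with $u$, whose annihilator is $(c)$, shows that $s'(r)\equiv r$ modulo $c$. A linear form in $R$ with vanishing $k$-th power is a multiple of $x_1$ or of $x_2$. Therefore $s'=\id$ or $s'=s$.

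If $s'=\id$, then composing \eqref{twice} with $\iota$ gives $cB\circ\iota=0$. By \eqref{endB} the morphism $\iota$ is non-zero, so the $R$-linear isomorphism $\Hom(\sigma,B)\cong\Hom(\one,B\sigma^{-1})\cong\Hom(\one,B(1))$ sends it to a non-zero multiple of $\chi$. This contradicts $\chi\circ c\neq0$. So $s'=s$.

Let $r$ be linear. Then $rB-Bs(r)$ vanishes on $\iota$, and by \eqref{endB} it is a scalar multiple of $\chi\circ\pi$. Composing with $\chi$ identifies the scalar as $\partial(r)$. The twisted Leibniz rule for $\partial$ gives the general case.
\end{proof}

In particular $B$ is self-adjoint, with unit $\delta\circ\chi$ and counit $\pi\circ\mu$.

We place these data on the strands $i,i+1$ and denote them by $B_i,\sigma_i,u_i$ and so on. We rescale $\chi_i$, and inversely $\mu_i$, so that $\pi_i\circ\chi_i=\alpha_i$. By naturality of the interchange isomorphisms, \eqref{forcing} holds for $B_i$ and all polynomials in $x_1,\dots,x_n$. The arguments below are unaffected by a common rescaling of the $x_i$. We may therefore prove each statement on the strands it involves, numbered from $1$, and add the other strands afterwards. A \emph{word} is a composite of objects $B_i$.

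\subsection{Three strands}
Let $|i-j|=1$, and define morphisms of degree zero
\[
p=B_i\chi_jB_i\circ\delta_i\colon B_i\to B_iB_jB_i,\qquad
p'=\mu_i\circ B_i\pi_jB_i\colon B_iB_jB_i\to B_i.
\]
Proposition~\ref{digon} gives $p'\circ p=\partial_i(\alpha_j)=-1$. So $e_{iji}=\id+p\circ p'$ is an idempotent. Its image $C_{iji}$ satisfies $B_iB_jB_i\cong C_{iji}\oplus B_i$.

\begin{prop}[The Hecke relation]\label{hecke}
There is an isomorphism $C_{121}\cong C_{212}$.
\end{prop}

\begin{proof}
Choose any isomorphism $\sigma_1\sigma_2\sigma_1\cong\sigma_2\sigma_1\sigma_2$. Then $u_1\sigma_2\sigma_1$ and $\sigma_2\sigma_1u_2$ are non-zero elements of the same space. That space is isomorphic to the part of bidegree $(1,-1)$ of $\Hom(\one_3,\sigma_2)$, which is one-dimensional. So the fibres are isomorphic:
\[
Y:=B_1\sigma_2\sigma_1\cong\sigma_2\sigma_1B_2.
\]
Write each $\sigma_i$ as the fibre of $\pi_i$. Then $B_1\sigma_2\sigma_1$ is the total object of
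\[
B_1B_2B_1\longrightarrow B_1B_1(1)\oplus B_1B_2(1)\longrightarrow B_1(2).
\]
By Gaussian elimination, the last term cancels against the image of $\delta_1$. The map $\mu_1$ identifies what remains of $B_1B_1(1)$ with $B_1$. The component $B_1B_2B_1\to B_1$ is then $\pm p'$, so this copy of $B_1$ cancels against the image of $p$. The same cancellations apply to $\sigma_2\sigma_1B_2$. We obtain exact triangles
\[
B_1B_2[-1](1)\xrightarrow{\ g\ }Y\longrightarrow C_{121},\qquad
B_1B_2[-1](1)\xrightarrow{\ g'\ }Y\longrightarrow C_{212}.
\]
It suffices to show that $g$ and $g'$ are non-zero and proportional.

By self-adjointness, $\Hom(B_1B_2,Y)\cong\Hom(\one,B_1YB_2)$. The two descriptions of $Y$ show that $B_1Y$ and $YB_2$ are both isomorphic to $Y(1)\oplus Y(-1)$. Proposition~\ref{wide} gives $\Tr Y\cong B_1\sigma_1[-1](1)\cong B_1[-1]$. Hence
\[
\gdim\Hom(B_1B_2,Y)=t\,[2]^2q\{k\}\{k-1\}.
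\]
The coefficient of $tq^{-1}$ is $1$, so $g$ and $g'$ lie in a one-dimensional space.

If one of them were zero, $B_1B_2(1)$ would be a summand of the corresponding $C_{iji}$. Now $\Hom(\one,B_iB_j)$ has graded dimension $q^2\{k\}\{k-1\}^2$, so $\Hom(\one,B_1B_2(1))$ is non-zero in degree one. The space $\Hom(\one,B_iB_jB_i)\cong\Hom(B_iB_i,B_j)$ has graded dimension $[2]q^2\{k\}\{k-1\}^2$. Its part of degree one is one-dimensional and comes from the summand $B_i$. So $\Hom(\one,C_{iji})$ vanishes in degree one, a contradiction.
\end{proof}

\subsection{Dimensions of morphism spaces}
Let $\cH_n$ be the Hecke algebra over $\mZ[q^{\pm1}]$. It has generators $b_1,\dots,b_{n-1}$ and relations
\begin{gather*}
b_i^2=[2]b_i,\qquad b_ib_j=b_jb_i\quad(|i-j|>1),\\
b_ib_jb_i-b_i=b_jb_ib_j-b_j\quad(|i-j|=1).
\end{gather*}
We have shown that the $B_i$ satisfy these relations in the split Grothendieck ring of the additive category of summands of words, with $q$ acting as $(-1)$. Morphism spaces between words are finite dimensional by Lemma~\ref{generation}. So $\gdim\Hom(\one,-)$ defines a linear functional $\tr_n$ on $\cH_n$. Lemma~\ref{trace} and Proposition~\ref{wide} give $\tr_1(1)=\{k\}$ and
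\begin{equation}\label{markov}
\tr_n(h)=\{k\}\tr_{n-1}(h),\qquad
\tr_n(hb_{n-1}h')=q\{k-1\}\tr_{n-1}(hh')
\end{equation}
for $h,h'\in\cH_{n-1}$. By self-adjointness $\tr_n$ is a trace. It is a specialisation of Ocneanu's trace \cite{Jones}.

\begin{cor}\label{pure}
Let $M$ and $N$ be words, with classes $m,m'\in\cH_n$. Then $\Hom(M,N)$ is pure, of graded dimension $\tr_n(\omega(m)m')$. Here $\omega$ is the anti-automorphism of $\cH_n$ fixing $q$ and all $b_i$.
\end{cor}

\begin{proof}
The formula follows from self-adjointness. Since $\cH_n=\cH_{n-1}+\cH_{n-1}b_{n-1}\cH_{n-1}$, the rules \eqref{markov} show that $\tr_n$ takes values in $\mZ[q^{\pm1}]$. This is purity.
\end{proof}

\section{Natural transformations and the Soergel calculus}\label{S5}

We recall the presentation of $\cS_n$ due to Elias and Khovanov \cite{EK}, in the form given in \cite[Section 5]{EW}.

\medskip\noindent
\textbf{Fact 1.} The graded monoidal category $\cS_n$ is generated by objects $B_1,\dots,B_{n-1}$. Its morphisms are generated by the polynomials in $x_1,\dots,x_n$, the morphisms $\chi_i,\pi_i,\mu_i,\delta_i$, crossings $B_iB_j\to B_jB_i$ for $|i-j|>1$, and six-valent vertices $J_{ij}\colon B_iB_jB_i\to B_jB_iB_j$ of degree zero for $|i-j|=1$. The relations are as follows.
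\begin{enumerate}[({S}1)]
\item Each $B_i$ is a Frobenius object satisfying $\mu_i\circ\delta_i=0$, $\pi_i\circ\chi_i=\alpha_i$ and \eqref{forcing}.
\item Opposite crossings are inverse to each other. A strand $B_i$ slides past every vertex all of whose labels $j$ satisfy $|i-j|>1$.
\item Rotating $J_{ij}$ by one strand gives $J_{ji}$.
\item $J_{ij}\circ B_iB_j\chi_i=e_{jij}\circ\chi_jB_iB_j$.
\item $J_{ij}\circ\mu_iB_jB_i=B_jB_i\mu_j\circ J_{ij}B_j\circ B_iJ_{ij}$.
\item (Zamolodchikov relation.) For three consecutive labels, written $1,2,3$, the composites
\begin{gather*}
121321\to212321\to213231\sim231213\to232123\to323123,\\
121321\sim123121\to123212\to132312\sim312132\to321232\to321323\sim323123
\end{gather*}
agree. Arrows stand for six-valent vertices and $\sim$ for crossings.
\end{enumerate}

\begin{prop}\label{functor}
The data of Section~\ref{S4} extend to a graded monoidal functor $\Phi\colon\cS_n\to\cC_n$.
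\end{prop}

We already know (S1). We send the crossings to the interchange isomorphisms, so that (S2) holds by naturality. The rest of this section defines $J_{ij}$ and verifies (S3) to (S6).

Put $P=b_1b_2b_1-b_1$. Then $b_iP=Pb_i=[2]P$ for $i=1,2$, and $P^2=[2][3]P$. From \eqref{markov} and the identity $[2]q\{k-1\}-\{k\}=q^2\{k-2\}$ we get
\begin{equation}\label{trP}
\tr_3(P)=q^3\{k\}\{k-1\}\{k-2\}.
\end{equation}
If $k=2$, it follows that $C_{iji}=0$ and $e_{iji}=0$. Then $J_{ij}=0$ satisfies all remaining relations. So assume $k\geq3$.

For a morphism $f$ between words, let $\ev(f)\in\End(\one)$ be obtained by attaching $\chi$ to every strand of the source and $\pi$ to every strand of the target. Rotating $f$ does not change $\ev(f)$. The unit and counit relations give
\begin{equation}\label{eve}
\ev(e_{iji})=\alpha_i^2\alpha_j+\alpha_i\alpha_j^2.
\end{equation}
This is the Vandermonde determinant in three variables. It is non-zero in $\End(\one_3)$ because $k\geq3$.

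\subsection{Relations with two labels}

\begin{lemma}\label{detect}
Let $\{i,j\}=\{1,2\}$, and let $M$ be a word of length $m$ in $B_1,B_2$. The morphisms $f\colon M\to B_jB_iB_j$ of degree $3-m$ with $f=e_{jij}\circ f$ form a one-dimensional space, and $\ev$ is injective on it.
\end{lemma}

\begin{proof}
Write $C=C_{jij}$. The space $\Hom(M,C)$ has graded dimension $[2]^m\tr_3(P)$, which gives the first claim.

Let $l\in\{1,2\}$. By Proposition~\ref{hecke}, $C$ is a summand of a word beginning with $B_l$. Hence $\pi_lC$ is a split epimorphism. By adjunction, composition with $\chi_lM'$ is a surjection $\Hom(B_lM',C)\to\Hom(M',C)$ for every word $M'$. It is thus bijective on the parts of lowest degree. This reduces the second claim to $m=0$. There the space is spanned by $e_{jij}\circ\chi_j\chi_i\chi_j$, and \eqref{eve} applies.
\end{proof}

Define $J_{ij}$ to be the unique morphism of degree zero with
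\[
J_{ij}=e_{jij}\circ J_{ij},\qquad\ev(J_{ij})=\alpha_i^2\alpha_j+\alpha_i\alpha_j^2.
\]
It exists by the proof of the lemma. The two sides of (S4) have the same evaluation, so (S4) holds.

The space $\Hom(B_iB_jB_i,B_j)$ has graded dimension $[2]\tr_3(P)+\tr_3(b_ib_j)$, which lies in $q^2\mZ[q]$. So the condition $f=e_{jij}\circ f$ in Lemma~\ref{detect} is automatic for $M=B_iB_jB_i$ and for $M=B_iB_iB_jB_i$. The first case, together with the rotation invariance of $\ev$, gives (S3). The second case reduces (S5) to an equality of evaluations. That equality follows from the next lemma, since (S5) holds in $\cS_n$.

\begin{lemma}\label{evaluation}
Consider a diagram in the generators of \textbf{Fact 1}. Suppose that every six-valent vertex is joined to the boundary by an edge, which may cross other strands. Then its evaluation in $\cC_n$ is the image of its evaluation in $\cS_n$.
\end{lemma}

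\begin{proof}
After the boundary has been capped off, each six-valent vertex has an edge ending in a univalent vertex. Relations (S2) to (S4) remove these six-valent vertices one at a time. A closed diagram without six-valent vertices reduces to a polynomial by (S1) and (S2): one empties and removes innermost faces, and contracts the remaining trees. All these steps are valid in both categories.
\end{proof}

\subsection{The Zamolodchikov relation}
Let $U=B_1B_2B_1B_3B_2B_1$ and $V=B_3B_2B_3B_1B_2B_3$ in $\cC_4$.

\begin{lemma}\label{count}
The space of morphisms $U\to V$ of degree zero has dimension $1$ if $k=3$, and dimension $2$ if $k\geq4$.
\end{lemma}

\begin{proof}
Let $Q=b_2b_3b_2-b_2$, and let $\Omega=Pb_3b_2b_1-Pb_3-[2]P$. This is the Kazhdan--Lusztig basis element of the longest permutation. It satisfies $b_i\Omega=\Omega b_i=[2]\Omega$ and $\Omega^2=[2][3][4]\Omega$. The classes of $U$ and $V$ are
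\[
\Omega+(b_3P+Pb_3+[2]P)+b_1b_3
\qquad\text{and}\qquad
\Omega+(b_1Q+Qb_1+[2]Q)+b_1b_3.
\]
The rules \eqref{markov} give $\tr_4(\Omega)=q^6\{k\}\{k-1\}\{k-2\}\{k-3\}$, and
\begin{align*}
\tr_4(PQ)&=[2]q^2\{k-2\}\tr_3(P),\\
\tr_4(Pb_3)&=q\{k-1\}\tr_3(P),\\
\tr_4(b_1Q)&=q^2\{k-2\}\tr_3(b_1b_2).
\end{align*}
These last three values lie in $q^4\mZ[q]$. We now apply Corollary~\ref{pure} term by term.

Each pairing of two bracketed terms equals $[2]^2\tr_4(PQ)$. A pairing of a bracketed term with $b_1b_3$ equals $[2]^2\tr_4(Pb_3)$ or $[2]^2\tr_4(b_1Q)$. A pairing of $\Omega$ with any other term equals $[2]^2[3]\tr_4(\Omega)$ or $[2]^2\tr_4(\Omega)$. None of these has a constant term.

The pairing of $b_1b_3$ with itself is $[2]^2q^2\{k\}^2\{k-1\}^2$, with constant term $1$. The pairing of $\Omega$ with itself is zero for $k=3$, and has constant term $1$ for $k\geq4$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{functor}]
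Define $\kappa\colon B_1B_3\to U$ as follows. Apply $\delta_1$ twice, move $B_3$ past the last copy of $B_1$, and insert the two copies of $B_2$ using $\chi_2$. Up to crossings, $\kappa$ is a composite of two maps of the form $p$, so it is a split monomorphism. Similarly $B_1B_3$ is a summand of $V$. Hence $f\mapsto f\circ\kappa$ is non-zero on the space in Lemma~\ref{count}. Its kernel is zero if $k=3$, and has dimension at most one if $k\geq4$.

By coassociativity and (S2), $\kappa$ factors through $p$ on the first three letters of $121321$. After a crossing it also factors through $p$ on the last three letters of $123121$. We have $J_{12}\circ p=0$, because $\Hom(B_1,C_{212})$ starts in degree two. So both composites in (S6) lie in the above kernel. This settles $k=3$.

Let $k\geq4$. Lemma~\ref{evaluation} applies to both composites. In $\cS_4$ each of them is the projection onto the summand indexed by the longest permutation, followed by its inclusion, see \cite{El}. Its evaluation is therefore a non-zero multiple of the Vandermonde determinant in four variables, and this remains non-zero modulo the $x_i^k$. So in $\cC_4$ the two composites lie on one line and have the same non-zero evaluation. They are equal.
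\end{proof}

\section{Identifying the link homology}\label{S6}

\subsection{The kernel of $\Phi$}
The \emph{horizontal trace} of $\cS_n$ has the same objects as $\cS_n$, and its morphisms are Soergel diagrams drawn on an annulus. Formally, a morphism $M\to N$ is represented by some $g\colon XM\to NX$. One identifies $g\circ hM$ with $Nh\circ g$ whenever $g\colon X'M\to NX$ and $h\colon X\to X'$. The next fact is the annular evaluation of Queffelec and Rose \cite{QR2}, in the form established in \cite{GW,GHW}. It uses characteristic zero.

\medskip\noindent
\textbf{Fact 2.} In the horizontal trace of $\cS_n$, every object $M$ is a summand of a finite sum of shifts of $\one$. That is, $\id_M=\sum_la_l\circ a_l'$ for finitely many homogeneous annular morphisms $a_l'\colon M\to\one$ and $a_l\colon\one\to M$.

\begin{prop}\label{kernel}
Let $\Psi\colon\cS_n\to\cA$ be a graded $\mC$-linear monoidal functor which induces an isomorphism $\mC[x_1,\dots,x_n]/(x_1^k,\dots,x_n^k)\cong\End_\cA(\one)$. Then $\Psi$ is full and its kernel is $I_k$.
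\end{prop}

\begin{proof}
Clearly $\Psi$ kills $I_k$. By self-adjointness it is enough to consider morphisms with source $\one$.

An annular diagram acts on $f\colon\one\to\Psi M$ by inserting $f$ into the hole. Explicitly, let $X^\vee$ be the reverse of the word $X$. Then $g\colon XM\to NX$ sends $f$ to
\[
N\,\mathrm{cap}_X\circ gX^\vee\circ XfX^\vee\circ\mathrm{cup}_X,
\]
where we have omitted $\Psi$. Since $\cS_n$ is pivotal, this makes $M\mapsto\Hom_\cA(\one,\Psi M)$ a functor on the horizontal trace.

By \textbf{Fact 2} we have $f=\sum_la_l(a_l'(f))$. Each $a_l'(f)$ is an endomorphism of $\one$, hence the image of a polynomial. So $f$ lies in the image of $\Psi$.

Now let $f\colon\one\to M$ be a morphism of $\cS_n$ with $\Psi(f)=0$. The polynomials $a_l'(f)$ are killed by $\Psi$, so they lie in $(x_1^k,\dots,x_n^k)$. Thus $f=\sum_la_l(a'_l(f))$ lies in $I_k$.
\end{proof}

We apply this to $\Phi$, with $\cA$ consisting of the morphisms of cohomological degree zero in $\cC_n$. By Corollary~\ref{pure} we obtain, for all words $M$ and $N$,
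\begin{equation}\label{homs}
\Hom_{\cC_n}(\Phi M,\Phi N)\cong\mK\otimes_\mC\Hom_{\cS_n/I_k}(M,N).
\end{equation}

\subsection{Braid closures}
For a braid word $\beta$ on $n$ strands, let $\mathsf{R}_\beta$ be its Rouquier complex. It is the product of the complexes
\[
B_i\xrightarrow{\ \pi_i\ }\one(1)\qquad\text{and}\qquad\one(-1)\xrightarrow{\ \chi_i\ }B_i
\]
for the negative and the positive crossings respectively, with $B_i$ in cohomological degree zero. Let $w$ be the writhe of $\beta$ and $\hat\beta$ its closure. The following description of $\KR_k$ also fixes our conventions for it.

\medskip\noindent
\textbf{Fact 3.} (\cite{MSV,MV,Vaz,QR1}.) There is a graded monoidal functor $\Psi_k$ from $\cS_n$ to the category of $\mathfrak{sl}(k)$ foams on $n$ upward strands. It sends $B_i$ to the wide edge and induces $\End(\one)\cong\mC[x_1,\dots,x_n]/(x_1^k,\dots,x_n^k)$. The space $\KR_k(\hat\beta)$ is the cohomology of
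\[
\Hom(\one,\Psi_k\mathsf{R}_\beta)[-w]\bigl(kw+n(k-1)\bigr).
\]

By Proposition~\ref{kernel}, this complex can be computed in $\cS_n/I_k$.

\begin{proof}[Proof of Theorems~\ref{main1} and~\ref{main2}]
We first determine the shifts. Closing a strand equals $\Tr$ followed by a shift of some bidegree $\gamma$, and $F(X_-)$ is the shift of $\sigma$ by some bidegree $\phi$. The first Reidemeister move and Proposition~\ref{wide}(1) give
\[
\gamma+\phi=(1,-1),\qquad\gamma-\phi=(-1,2k-1).
\]
So $\gamma=(0,k-1)$ and $\phi=(1,-k)$. If $\mK\neq\mC$, these equalities, and the shifts below, are to be read in the total grading.

Let $L=\hat\beta$, and let $\sigma_\beta$ be the corresponding product of the $\sigma_i^{\pm1}$. Lemma~\ref{trace} gives
\[
H(L)\cong\Hom(\one_n,\sigma_\beta)[-w]\bigl(kw+n(k-1)\bigr).
\]
By \eqref{triangles} we have $\sigma_i\cong\Cone(\pi_i)[-1]$ and $\sigma_i^{-1}\cong\Cone(\chi_i)$. Choose closed representatives of $\pi_i$ and $\chi_i$. Then $\sigma_\beta$ is isomorphic to the total object of a commutative cube whose vertices are shifted words.

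Filter the morphism complex from $\one_n$ to this total object by the height in the cube. The filtration is finite. The first page of its spectral sequence is the complex $\Hom(\one,\Phi\mathsf{R}_\beta)$. By \eqref{homs} and \textbf{Fact 3}, the second page, with the above shift, is $\mK\otimes\KR_k(L)$. Setting $\tau=1$ proves Theorem~\ref{main2}.

Now let $\mK=\mC$. By purity the first page is concentrated in one row, so there are no further differentials. This proves Theorem~\ref{main1}(1).

By Lemma~\ref{generation} and \eqref{triangles}, the shifts of tangles and the shifts of words generate the same thick subcategory of $\cC_n$. The morphism complexes between internally shifted words have cohomology only in cohomological degree zero. By truncation, the dg category they form is quasi-equivalent to its cohomology category, and this is $\cS_n/I_k$ by \eqref{homs}. Passing to summands and bounded twisted complexes gives the equivalence in Theorem~\ref{main1}(2). It takes the above cube to $\mathsf{R}_\beta$.
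\end{proof}

\section{The hypotheses, and a question}

Some form of locality is necessary. The symmetric homologies of \cite{RW,QRS} are defined from Rouquier complexes of closed braids. They categorify $\mathbf{P}_k$ and have skein exact sequences, yet they differ from $\KR_k$. By Theorem~\ref{main1} they do not come from local skein invariants.

Our axioms do not cover everything. We work in characteristic zero and exclude signs depending on the internal degree, so nothing is claimed about odd link homologies. We also require that a $2$-morphism can be extended by further strands. The functors of \cite{MS} are not given with this structure, so our theorem does not replace the comparison in \cite{MW}.

Finally, the form of the third term in \eqref{skein} was used in an essential way in Section~\ref{S3}. The weakest conceivable quadratic relation would ask only that $\sigma^{-1}$ lie in the thick subcategory generated by the shifts of $\one$ and $\sigma$.

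\medskip\noindent
\textbf{Question.} Up to regrading and mirror images, does Theorem~\ref{main1} remain true when (A4) is replaced by this condition?

\end{document}
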